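\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\fr}{\mathfrak}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
{\Large\bf On the Automorphism Groups\medskip\\ of Compact Homogeneous Manifolds}\footnote{{\bf Mathematics Subject Classification:} 32M05, 32M10, 22E40}\footnote{{\bf Keywords and Phrases:} compact homogeneous manifolds, automorphism groups, Remmert's question}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}\small\sl
We find, for every $n$, the largest dimension of the automorphism group of a compact homogeneous complex manifold of dimension $n$. It equals $n^2+2n$ for $n\le18$, and $3^m+3m+j(j+2)$ for $n=3m+1+j\ge19$, $0\le j\le2$. Thus Remmert's question has a positive answer precisely up to dimension 18.

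We also determine all manifolds on which the maximum is attained.
\end{quotation}

\section{Introduction}

Let $X$ be a connected compact complex manifold of dimension $n$. The group $\Aut(X)$ of its holomorphic automorphisms is a complex Lie group, and $X$ is called homogeneous if this group is transitive. All dimensions below are complex.

Our problem is to find the maximum $d(n)$ of $\dim\Aut(X)$ over all homogeneous $X$ of dimension $n$. Without homogeneity there is no maximum, as the Hirzebruch surfaces show. If $X$ is homogeneous and K\"ahler, the classification of Borel and Remmert \cite{BR} gives $\dim\Aut(X)\le n^2+2n$, with equality only for $\PP^n$. Remmert asked whether the same inequality holds without the K\"ahler assumption (see \cite{A}, \cite{SW}). Akhiezer proved that $d(n)$ is finite \cite{A}. Snow and Winkelmann \cite{SW}, building on a construction of Otte, then showed that Remmert's inequality fails for $n\ge19$. Their simplest manifolds are as follows.
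\medskip

\noindent{\bf Example.} For $m\ge1$ put $S=SL_2(\CC)^m$, $V=(S^2\CC^2)^{\otimes m}$ and $G_m=S\ltimes V$. Let $B\subset S$ be the product of the lower triangular subgroups and $V'\subset V$ the $B$-invariant hyperplane. Then
$$
L_m:=(B\ltimes V)/V'\simeq(\CC^*)^m\ltimes\CC^{m+1},
$$
where the torus acts by the characters $t_1^{-2},\dots,t_m^{-2},(t_1\cdots t_m)^2$. Given a cocompact discrete subgroup $\Gamma\subset L_m$, let $X_m(\Gamma)$ be the quotient of $G_m$ by the preimage of $\Gamma$ in $B\ltimes V$. This is a compact manifold of dimension $3m+1$, fibered over $(\PP^1)^m$ with fiber $L_m/\Gamma$. Since $V$ is irreducible, the Lie algebra of $G_m$ acts faithfully, so $\dim\Aut(X_m(\Gamma))\ge3^m+3m$.

To obtain $\Gamma$, take the ring of integers $\mathcal O$ of a totally real field of degree $m+1$. The real embeddings make $\mathcal O+i\mathcal O$ a lattice in $\CC^{m+1}$. By Dirichlet's theorem the totally positive units form a cocompact discrete subgroup of $\{s\in(\CC^*)^{m+1}:\prod s_l=1\}$, a group finitely covered by our torus. The preimage of these units and $\mathcal O+i\mathcal O$ generate a suitable $\Gamma$.
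\medskip

The best upper estimate known to us is Snow's \cite{S}: $d(n)\le n^2-1+\binom{2n-1}{n-1}$ for $n\ge3$. This leaves the growth of $d(n)$ between roughly $3^{n/3}$ and $4^n$, and does not locate the first failure of Remmert's inequality. We settle both matters.

\begin{theorem}\label{bound}\sl Let $X$ be a connected compact homogeneous complex manifold of dimension $n=3m+1+j$, where $m\ge0$ and $0\le j\le2$.
\smallskip

\noindent{\bf (a)} If $n\le18$, then $\dim\Aut(X)\le n^2+2n$.
\smallskip

\noindent{\bf (b)} If $n\ge19$, then $\dim\Aut(X)\le3^m+3m+j(j+2)$.
\end{theorem}

Both bounds are attained, so they give the exact value of $d(n)$. Moreover, the maximal dimension characterizes the manifolds already mentioned.

\begin{theorem}\label{equal}\sl In the setting of Theorem \ref{bound}:
\smallskip

\noindent{\bf (a)} For $n\le18$, equality holds if and only if $X$ is biholomorphic to $\PP^n$.
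\smallskip

\noindent{\bf (b)} For $n\ge19$, equality holds if and only if $X$ is biholomorphic to $X_m(\Gamma)\times\PP^j$ for some cocompact discrete subgroup $\Gamma\subset L_m$.
\end{theorem}

A related problem is treated for Kobayashi-hyperbolic manifolds by Isaev and Krantz \cite{IK}. They control the automorphism group through a linear representation attached to the isotropy subgroup. Compactness of that subgroup restricts the representation, which is split into tensor factors along the simple ideals, and the size of each factor is compared with the dimension of the manifold. In our situation the isotropy subgroup need not be compact, but it is cocompact in the normalizer of its identity component. This yields an arithmetic restriction on the representation (Lemma \ref{trace}), after which a comparison of the same kind can be made. The use of the normalizer, its unimodularity and highest weights in this problem goes back to \cite{A} and \cite{S}. The additional ingredients here are the refinement of unimodularity in Lemma \ref{trace} and the count in Lemma \ref{chains}.

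Sections 2 and 3 contain the proofs of Theorems \ref{bound} and \ref{equal}, respectively.

\section{Proof of Theorem \ref{bound}}

We begin with the lemma that exploits cocompactness.

\begin{lemma}\label{trace}\sl Let $L$ be a connected complex Lie group with a cocompact discrete subgroup $\Gamma$. Let $\fr n$ be the nilradical of its Lie algebra $\fr l$, and put $\fr n^1=\fr n$, $\fr n^{k+1}=[\fr n,\fr n^k]$, $M_k=\fr n^k/\fr n^{k+1}$. Denote by $\mathcal C(k,\delta)$ the list, with multiplicities, of the $\delta$-dimensional composition factors of the $\fr l$-module $M_k$. Then for all $k,\delta\ge1$ and $\xi\in\fr l$,
$$
\sum_{W\in\mathcal C(k,\delta)}\operatorname{tr}(\xi|W)=0 .
$$
\end{lemma}

\pf{Lemma \ref{trace}} We may take $L$ simply connected. We use three known facts.
\begin{itemize}
\item In a connected Lie group whose Levi subgroup has no compact simple factors, such as $L$, a lattice meets the nilradical in a lattice (\cite{M}; see also \cite{G}).
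\item A lattice in a simply connected nilpotent group meets every term of the lower central series in a lattice \cite[Chapter II]{R}.
\item In any finite-dimensional holomorphic representation, the images of $\Gamma$ and $L$ have the same Zariski closure \cite[Chapter 3]{W}.
\end{itemize}
By the first two, the real vector space $M_k$ contains a $\Gamma$-invariant lattice $\Lambda$. By the third, the composition factors of $M_k$ remain irreducible under $\Gamma$. Hence the $\delta$-dimensional composition factors of the $\Gamma$-module $\Lambda\otimes_{\mathbb Z}\CC\simeq M_k\oplus\overline{M_k}$ are the $W\in\mathcal C(k,\delta)$ and their conjugates.

Put $\chi(g)=\prod_{W\in\mathcal C(k,\delta)}\det(g|W)$ for $g\in L$. Field automorphisms of $\CC$ act on $\Lambda\otimes\CC$, commute with $\Gamma$, and preserve dimensions of composition factors. So $|\chi(g)|^2$ is rational for $g\in\Gamma$. It is also a product of eigenvalues of an integer matrix, hence a positive integer. The same is true for $g^{-1}$, and therefore $|\chi|=1$ on $\Gamma$. As $L/\Gamma$ is compact, $|\chi|=1$ on $L$. Being holomorphic, $\chi$ is trivial, and it remains to differentiate. \qed

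Now write $X=G/H$, where $G$ is the universal cover of the identity component of $\Aut(X)$. Then $\fr h$ contains no nonzero ideal of $\fr g$. By the normalizer theorem (\cite{BR}, \cite{T}), the normalizer $P$ of the identity component $H^0$ is a connected subgroup containing $H$ and the radical of $G$, and $Q=G/P$ is a flag manifold. Lemma \ref{trace} applies to $L=P/H^0$ and $\Gamma=H/H^0$, and we keep its notation. Thus $\fr l=\fr p/\fr h$ and $n=\dim Q+\dim\fr l$.

Let $\fr k$ be the largest ideal of $\fr g$ contained in $\fr p$. A Levi decomposition gives $\fr g=\fr s\ltimes\fr k$, where $\fr s$ is semisimple, acts faithfully on $Q$, and satisfies $[\fr s,\fr k]=[\fr s,\operatorname{rad}\fr g]$. Choose a Cartan subalgebra $\fr t\subset\fr s$ and positive roots $\gamma$ so that the parabolic subalgebra $\fr p\cap\fr s$ contains $\fr t$ and the root vectors $f_\gamma$ of all weights $-\gamma$. Write $\fr p\cap\fr s=\fr m\oplus\fr u$, with Levi subalgebra $\fr m\supset\fr t$ and nilradical $\fr u$. The algebra $\fr m$ acts completely reducibly on $\fr p$ and on its subquotients.

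Let $\fr a$ be the image of $\fr k$ in $\fr l$, and $Y$ the span of the highest weight vectors of the $\fr s$-module $\fr k$. Put $a=\dim\fr a$ and $\nu=\dim Y$, so that $\fr k$ has $\nu$ irreducible summands. Both $\fr u$ and $[\fr s,\fr k]$ lie in $[\fr p,\operatorname{rad}\fr p]$, and hence map into $\fr n$. In particular, all vectors of nonzero weight in $\fr a$ belong to $\fr n$.

\begin{lemma}\label{basic}\sl Let $\gamma$ be a positive root.
\smallskip

\noindent{\bf (a)} The map $Y\to\fr a$ is injective.
\smallskip

\noindent{\bf (b)} If $v\in\fr a$ has weight $\eta$ and $\eta(\gamma^\vee)<0$, then $v\in f_\gamma\cdot(\fr a\cap\fr n)$.
\smallskip

\noindent{\bf (c)} If $f_\gamma\in\fr h+\fr k$, then $f_\gamma\in\fr h$.
\end{lemma}

\pf{Lemma \ref{basic}} A highest weight vector in $\fr k\cap\fr h$ would generate an $\fr s$-submodule of $\fr k\cap\fr h$. Since $\fr k$ normalizes $\fr h$, it would then generate an ideal of $\fr g$ inside $\fr h$. This gives (a).

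For (b), lift $v$ to a weight vector in $[\fr s,\fr k]$ and use the $\fr{sl}_2$-subalgebra of $\gamma$.

For (c), let $v\in\fr a\cap\fr n$ be the image of $f_\gamma$. By (b), $v=[v,v']$ for some $v'\in\fr n$. As $\fr n$ is nilpotent, $v=0$. \qed

We say that $\gamma$ {\it survives} if $f_\gamma\notin\fr h$. The {\it degree} of $\gamma$ is the sum of its coefficients at the simple roots that are not roots of $\fr m$.

The algebra $\fr n/(\fr a\cap\fr n)$ is a nilpotent ideal of $\fr l/\fr a$, which is a quotient of $\fr m\oplus\fr u$. It is therefore spanned by the surviving $f_\gamma\in\fr u$ and by a subspace of the image of $\fr t$. That subspace is central, since it acts both semisimply and nilpotently. Let $A_k$ be the image of $\fr a\cap\fr n^k$ in $M_k$. As $\fr u$ is generated in degree one, we obtain:

\begin{quote}\sl
$M_k/A_k$ has a basis consisting of the $f_\gamma$ with $\gamma$ surviving and of degree $k$, together with some vectors of weight zero if $k=1$.
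\end{quote}

Call a simple ideal of $\fr s$ {\it active} if some weight of $\fr n$ is nonzero on its Cartan subalgebra.

\begin{lemma}\label{active}\sl All simple roots of an active ideal survive. The remaining simple ideals of $\fr s$ commute with $\fr k$.
\end{lemma}

\pf{Lemma \ref{active}} Let $\Delta_0$ be the set of simple roots $\alpha$ such that all weights of $\fr n$ vanish on $\alpha^\vee$.

Suppose that a simple root $\alpha$ does not survive. By Lemma \ref{basic}(b), all weights of $\fr a$ are nonnegative on $\alpha^\vee$. So is $-\gamma$ for every surviving $\gamma$, since otherwise $\gamma-\alpha$ is a positive root and $f_\gamma\in\CC[f_\alpha,f_{\gamma-\alpha}]\subset\fr h$. The trace of $\alpha^\vee$ on $\fr n$ is zero by Lemma \ref{trace}. Hence $\alpha\in\Delta_0$.

Next, let $\alpha\in\Delta_0$ and let $\alpha'$ be adjacent to $\alpha$. If $\alpha'$ is a root of $\fr m$, its reflection permutes the weights of $\fr n$, so $\alpha'\in\Delta_0$. Otherwise $\alpha'$ does not survive, because $-\alpha'$ is not a weight of $\fr n$, and again $\alpha'\in\Delta_0$. Thus $\Delta_0$ is a union of components of the Dynkin diagram, which proves the first statement.

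By Lemma \ref{basic}(a), every nonzero highest weight of $\fr k$ is a weight of $\fr n$. This proves the second statement. \qed

Let $\fr s_0$ be the sum of the inactive ideals and $q$ the dimension of the corresponding factor of $Q$. By the K\"ahler case, $\dim\fr s_0\le q(q+2)$. From now on $\fr t$, $\fr m$, $\fr u$ and all roots refer to the sum $\fr s'$ of the active ideals $\fr s_i$.

Let $\fr s_i$ have rank $r_i$ and $N_i$ positive roots, of which $u_i$ survive and $N_i'$ are roots of $\fr m$. Put
$$
n_i=N_i+r_i+u_i\ge N_i+2r_i .
$$
Then $n_i=3$ if $r_i=1$, and $n_i\ge7$ otherwise.

The ideal $(\fr h+\fr k)\cap\fr s'$ of $\fr m\oplus\fr u$ contains no $f_\alpha$ with $\alpha$ simple. Hence it meets $\fr m$ trivially. So $\fr s_i$ contributes $r_i+N_i'+u_i$ to $\dim\fr l/\fr a$, and it contributes $N_i-N_i'$ to $\dim Q$. Set
$$
y=\#\{i:r_i=1\},\qquad t=\sum_{r_i\ge2}n_i,\qquad x=a-\nu\ge0 .
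$$
We have shown that
\begin{equation}\label{count}
n\ge q+3y+t+x+\nu .
\end{equation}

It remains to estimate $\dim\fr k$ in terms of the same numbers. Fix the constants
$$
c=6^{1/6}=1.3480\ldots,\qquad K=3c^{-2}=1.6509\ldots
$$
Since $4/3<c<3/2$, we have $1+s\le Kc^s$ for all integers $s\ge0$.

\begin{proposition}\label{main}\sl Suppose that $\fr s'\ne0$. Then $\nu\ge1$ and
\begin{equation}\label{kbound}
\dim\fr k\le\max(3^yD,E)+(\nu-1)E,\qquad E=K^yc^{t+x},
\end{equation}
for some integer $D$ with $1\le D\le c^t$, and with $D\le8$ if $t\le8$. If $t=0$, inequality (\ref{kbound}) also holds with $E=2^x$.
\end{proposition}

\pf{Proposition \ref{main}} If $\fr k=0$, the nonzero weights of $\fr n$ are negative roots. By Lemma \ref{trace} there are none, so $\fr s'=0$. Hence $\nu\ge1$.

Write $V_\lambda$ for the irreducible $\fr s'$-module with highest weight $\lambda$. As an $\fr m$-module, $\fr a\cap\fr n$ is the direct sum of the composition factors of the $\fr l$-modules $A_k$. By Lemma \ref{basic}(a), we can therefore attach to each nontrivial summand $V_\lambda$ of $\fr k$ one of these factors, containing the irreducible $\fr m$-module with highest weight $\lambda$, in such a way that no one-dimensional factor is used twice. Call the summand {\it principal} if its factor belongs to $\mathcal C(1,1)$.

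We deal with the principal summands first. The weight of a one-dimensional factor of $A_1$ vanishes on the coroots of $\fr m$. It is nonnegative on every other simple coroot $\alpha^\vee$, by Lemma \ref{basic}(b) and the inclusion $f_\alpha\cdot\fr n\subset\fr n^2$. So it is dominant.

Every irreducible $\fr m$-submodule of the degree one part of $\fr u$ contains some $f_\alpha$ with $\alpha$ simple. Hence the nonzero weights of the one-dimensional factors of $M_1/A_1$ are the $-\alpha$, for $\alpha$ in some set $\Delta'$ of simple roots. By Lemma \ref{trace}, the dominant weights just considered add up to $\sigma=\sum_{\alpha\in\Delta'}\alpha$.

In particular, $\sigma$ is dominant. This forces $\Delta'$ to be a union of components of the Dynkin diagram, each of type $A_r$ or $B_r$. Such a component contributes to $\dim V_\sigma$ the factor $r^2+2r$ or $2r+1$, respectively. For $r\ge2$ this factor is at most $c^{N_i+2r_i}\le c^{n_i}$, the tightest case being $8<c^7$ for $A_2$. It is at most 8 if $n_i\le8$. Thus $\dim V_\sigma\le3^yD$ with $D$ as in the statement.

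Expanding the products in Weyl's dimension formula gives
$$
\dim V_\lambda+\dim V_{\lambda'}\le\dim V_{\lambda+\lambda'}+1 .
$$
So if there are $\nu_1\ge1$ principal summands, their total dimension is at most $3^yD+\nu_1-1$. Since $E\ge1$, it now suffices to prove that {\it every nontrivial summand that is not principal has dimension at most $E$.}

Let $h$ be the sum of the positive coroots and $f$ the sum of the $f_\alpha$ over the simple roots. They belong to a principal $\fr{sl}_2$-triple of $\fr s'$. Write $h=h'+h''$ and $f=f'+f''$, where $h'$ and $f'$ are the corresponding sums for $\fr m$. Then $h',f'$ belong to an $\fr{sl}_2$-triple of $\fr m$ (or are zero), $h''$ is central in $\fr m$, and $f''\in\fr u$. Hence $f$ acts on $M_k$ as $f'$. Also $h''\in\operatorname{rad}\fr p$ acts on each composition factor $W$ by a scalar $z(W)$, which is an integer.

Fix $(k,\delta)\ne(1,1)$. Let $\mathcal C_{\fr a}\subset\mathcal C(k,\delta)$ consist of the factors of $A_k$ with $z(W)<0$. Let $\mathcal C_i\subset\mathcal C(k,\delta)$ consist of the factors of $M_k/A_k$ spanned by root vectors of $\fr s_i$. Put $\kappa_i=4$ if $r_i=2$, and $\kappa_i=r_i+3$ if $r_i\ge3$.

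\begin{lemma}\label{chains}\sl The following holds:
\smallskip

\noindent{\bf (a)} $\sum_{W\in\mathcal C_{\fr a}}(|z(W)|+\delta-1)\le x$.
\smallskip

\noindent{\bf (b)} $\mathcal C_i$ is empty if $r_i=1$, and $\sum_{W\in\mathcal C_i}|z(W)|\le n_i-\kappa_i$ if $r_i\ge2$.
\end{lemma}

\pf{Lemma \ref{chains}} Both parts rest on the following observation.

\begin{quote}
{\bf Claim:} {\sl Let $U$ be an $f$-invariant subspace of a space on which $f$ acts. Suppose that the vectors $v_l=f^{d_l}w_l$ are linearly independent modulo $U$ and that $fv_l\in U$. Then all the vectors $f^sw_l$, $0\le s\le d_l$, are linearly independent.}
\end{quote}

\noindent Indeed, given a nontrivial relation, apply $f^p$, where $p$ is the largest value of $d_l-s$ occurring in it. The result is a nontrivial relation among the $v_l$ modulo $U$.

For (a), take an $\fr m$-submodule of $A_k$ isomorphic to the sum of all $W\in\mathcal C_{\fr a}$. Split each $W$ into irreducible modules for the triple of $\fr m$. In a piece of dimension $p+1$, the lowest vector is killed by $f$ and has $h$-weight $-d$, where $d=|z(W)|+p$. Since $|z(W)|\ge1$, the numbers $d$ arising from one $W$ add up to at least $|z(W)|+\delta-1$.

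Lift all these lowest vectors to $h$-eigenvectors $v_l\in\fr a\cap\fr n^k$, of weights $-d_l$. As $\fr a$ is a quotient of $\fr k$, on which the principal triple acts, $v_l=f^{d_l}w_l$ with $w_l\in\fr a$ of weight $d_l$. The Claim applies with $U=\fr n^{k+1}$.

The span of the $f^sw_l$ with $1\le s\le d_l$ meets the image of $Y$ trivially. Otherwise the intersection contains an $h$-eigenvector $v\ne0$. Its weight $p$ is nonnegative and $f^{p+1}v=0$, because $v$ comes from $Y$. But each term $f^sw_l$ of $v$ has $p=d_l-2s$, so that $s+p+1\le d_l$. The Claim then gives $f^{p+1}v\ne0$, a contradiction. Therefore $\sum d_l\le a-\nu=x$, and (a) follows.

For (b), let $f_{\beta_1},\dots,f_{\beta_e}$ be the lowest weight vectors of the factors in $\mathcal C_i$. Since $\beta_l(h')\ge0$, the factor containing $f_{\beta_l}$ satisfies
$$
|z(W)|=\beta_l(h'')\le\beta_l(h)=2\hgt\beta_l ,
$$
where $\hgt$ denotes height. If $\beta_l$ were simple, this factor would be one-dimensional and of degree one, which is excluded. So $\hgt\beta_l\ge2$, and $\mathcal C_i$ is empty if $r_i=1$.

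Let $r_i\ge2$. Consider the span of the negative root vectors of $\fr s_i$ modulo $\fr h$. It has dimension $u_i$ and is graded by height, and $f$ maps each component onto the next. Hence $f_{\beta_l}=f^{\hgt\beta_l-1}w_l$ with $w_l$ of height one. Apply the Claim, with $U$ spanned by the root vectors of degree greater than $k$. We get $\sum\hgt\beta_l$ independent vectors, of which exactly $e$ have height one and exactly $e$ have height two. The component of height two has dimension at most $r_i-1$, while that of height one has dimension $r_i$. So $e<r_i$ and
$$
\sum\hgt\beta_l\le u_i-1\le N_i-1 .
$$
This proves (b) for $r_i=2$.

For $r_i\ge3$ it is enough to check in addition that $\sum\hgt\beta_l\le N_i-2$. Let $\theta$ be the highest root. If $e\le1$, use $\hgt\theta\le N_i-r_i+1$. Let $e\ge2$. The part of $\fr u\cap\fr s_i$ of top degree is $\fr m$-irreducible, since a lowest weight vector in it is killed by all $f_\alpha$. Hence no $\beta_l$ equals $\theta$. Our independent vectors thus miss the height of $\theta$ as well as one direction of height one, and there are at most $N_i-2$ of them. \qed

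We also need an estimate for Weyl's formula. Let $\rho$ be the half-sum of the positive roots.

\begin{lemma}\label{weyl}\sl For a dominant integral weight $\lambda$ put
$$
\Pi_i=\prod_\gamma\Bigl(1+\frac{\lambda(\gamma^\vee)}{\rho(\gamma^\vee)}\Bigr)c^{-\lambda(\gamma^\vee)},
$$
where $\gamma$ runs over the positive roots of $\fr s_i$ that are not roots of $\fr m$. Then $\Pi_i\le K$ if $r_i=1$, and $\Pi_i\le c^{\kappa_i}$ if $r_i\ge2$. If $N_i'>0$, then $\Pi_i\le c^{\kappa_i}/K$.
\end{lemma}

\pf{Lemma \ref{weyl}} A coroot of height $l$ contributes $\psi_l(s)=(1+s/l)c^{-s}$, where $s=\lambda(\gamma^\vee)$. On the integers $s\ge\max(0,3-l)$ the function $\psi_l$ decreases. In particular, $\psi_2\le3/(2c)$, and $\psi_l\le1$ for $l\ge3$.

Order the simple roots $\alpha_1,\dots,\alpha_{r_i}$ so that each initial segment is connected. If $N_i'>0$, let $\alpha_1$ be a root of $\fr m$. Group the positive coroots according to the last index $p$ in their support. The $p$th group has one coroot of height one, exactly one of height two if $p\ge2$, and at least one of every height $l\le p$. On all its members $\lambda$ is at least $s:=\lambda(\alpha_p^\vee)$.

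If $s=0$ or $\alpha_p$ is a root of $\fr m$, the group contributes at most $3/(2c)$, and it contributes 1 when $p=1$. Otherwise it contributes at most
$$
\psi_1(s)\cdots\psi_p(s)=\binom{s+p}{p}c^{-ps}.
$$
For $p>5$ this does not exceed its value for $p=5$. Comparing consecutive values of $s$, we obtain the following bounds, all of which exceed $3/(2c)$.

\begin{center}
\begin{tabular}{|l|c|c|c|c|c|}
\hline
$p$ & 1 & 2 & 3 & 4 & $\ge5$\\ \hline
maximum attained at $s=$ & 2 & 2 & 2 & 1 & 1\\ \hline
bound & $K$ & $c^2$ & $5/3$ & $5c^{-4}$ & $c$\\ \hline
\end{tabular}
\end{center}

Their product is $3<c^4$ for $r_i=2$ and $5<c^6$ for $r_i=3$. For $r_i\ge4$ it is $25c^{r_i-8}<c^{r_i+3}$, since $c^{11}>26$. If $N_i'>0$, the first bound $K$ is replaced by 1. \qed

Now let $V_\lambda$ be a summand attached to a factor $W_0\in\mathcal C(k,\delta)$. Let $\delta_0\le\delta$ be the dimension of the irreducible $\fr m$-module with highest weight $\lambda$, and put $x'=\sum_{W\in\mathcal C_{\fr a}}|z(W)|$. Then
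\begin{equation}\label{xprime}
x'+\delta_0-1\le x .
\end{equation}
If $\mathcal C_{\fr a}\ne\emptyset$, this follows from Lemma \ref{chains}(a). Otherwise it holds because the $\fr m$-module $\fr a$ has at least $\nu$ irreducible summands, one of which has dimension $\delta_0$.

By Lemma \ref{trace}, the numbers $z(W)$ add up to zero over $\mathcal C(k,\delta)$. Since $z(W_0)=\lambda(h'')\ge0$, Lemma \ref{chains}(b) gives
$$
\lambda(h'')\le x'+t-\sum_{r_i\ge2}\kappa_i .
$$
Weyl's formula reads $\dim V_\lambda=\delta_0\,c^{\lambda(h'')}\prod_i\Pi_i$. If $\delta_0=1$, Lemma \ref{weyl} and (\ref{xprime}) yield $\dim V_\lambda\le K^yc^{t+x}$. If $\delta_0>1$, then some $N_i'$ is positive, and
$$
\dim V_\lambda\le\frac{\delta_0}{K}\,K^yc^{t+x'}\le K^yc^{t+x'+\delta_0-1}\le K^yc^{t+x}.
$$
Finally, if $t=0$, then $\dim V_\lambda=\prod_\alpha(1+\lambda(\alpha^\vee))\le2^{\lambda(h'')}\le2^x$. This establishes the proposition. \qed

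We return to Theorem \ref{bound}. Denote the asserted bound by $b(n)$. For every $n$ it is the larger of the two expressions in the theorem, and these are never equal. The function $b$ is strictly increasing, and
\begin{equation}\label{super}
b(n)+p(p+2)\le b(n+p)\qquad(n\ge1,\ p\ge0).
\end{equation}
This is clear if $n\le18$, or if $n\ge19$ and $j+p\le2$. In the remaining case $l=\lfloor(j+p)/3\rfloor\ge1$, and
$$
b(n+p)-b(n)\ge729(3^l-1)-8>(3l+2)(3l+4)\ge p(p+2).
$$

If $\fr s'=0$, then $\fr k=Y$, and (\ref{count}) gives
\begin{equation}\label{inactive}
\dim\fr g\le q(q+2)+n-q\le n^2+2n\le b(n).
\end{equation}

Suppose that $\fr s'\ne0$, and put
$$
\mu=\nu-1,\qquad w=t+x+\mu,\qquad n'=3y+w+1\le n-q .
$$
In view of (\ref{super}), it suffices to prove that
\begin{equation}\label{goal}
\dim\fr s'+\dim\fr k\le b(n'),\quad\hbox{with strict inequality if }w>0 .
\end{equation}

Let first $w\le5$. Then $t=0$ and $D=1$. Using $E=2^x$ in (\ref{kbound}), we get
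$$
\dim\fr k\le3^y-1+(\mu+1)2^{w-\mu}\le3^y+2^w-1 .
$$
Now $3^y+3y\le b(3y+1)$, and $2^w-1<w(w+2)$ for $1\le w\le5$. So (\ref{goal}) follows from (\ref{super}).

Let $w\ge6$. For $r_i\ge2$ we have $\dim\fr s_i=2N_i+r_i\le2n_i-6$, and hence
\begin{equation}\label{sbound}
\dim\fr s'\le3y+2w-6 .
\end{equation}
Also, (\ref{kbound}) implies
$$
\dim\fr k\le3^yc^w(1+\mu c^{-2y})c^{-\mu}.
$$
If $y\ge2$, then $1+\mu c^{-2y}\le c^\mu$, since $c^{-4}<c-1$. If $y=0$, use $1+\mu\le Kc^\mu$. If $y=1$, use $c^2+\mu\le2+\mu\le Kc^{\mu+1}$ and $3<c^4$. We obtain
\begin{equation}\label{two}
\dim\fr k\le
\begin{cases}
Kc^{n'-1}&\hbox{for }y\le1,\\
3^yc^w=(3/2)^{y/2}c^{n'-1}&\hbox{for }y\ge2 .
\end{cases}
\end{equation}

Assume that $n'\le18$. Then $n'\ge7$ and $y\le3$, so $\dim\fr k\le1.84\,c^{n'-1}$. This is less than $(n')^2$: the ratio is a logarithmically convex function of $n'$, and at the endpoints we have $11.1<49$ and $295<324$. Since $\dim\fr s'<2n'$, (\ref{goal}) holds.

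Assume that $n'\ge19$, and write $n'=3m'+1+j'$ with $0\le j'\le2$. Then $m'\ge6$ and $w=3(m'-y)+j'$. By (\ref{sbound}), $\dim\fr s'\le3m'+j'+(w-6)$. So it is enough to show that
$$
R:=3^{-m'}\dim\fr k<1-3^{-m'}(w-6).
$$
The right-hand side exceeds $0.98$, because $w-6\le3m'-4$. There are four cases.
\medskip

\noindent{\bf (i)} $y\le1$. By (\ref{two}), $R\le3(2/3)^{m'/2}\le8/9$.
\smallskip

\noindent{\bf (ii)} $y\ge2$ and $w\ne8,11$. By (\ref{two}), $R\le c^{j'}(2/3)^{(m'-y)/2}<0.9$.
\smallskip

\noindent{\bf (iii)} $y\ge2$ and $w=11$. Here $R\le c^{11}/27<0.99<1-5/729$.
\smallskip

\noindent{\bf (iv)} $w=8$. Here $y=m'-2\ge4$, so $E=3^yc^{8-\mu-2y}\le3^yc^{-\mu}$. By (\ref{kbound}), $9R\le D+\mu c^{-\mu}$. If $t=0$, this is at most $1+K$. If $t>0$, then $\mu\le1$ and $D\le8$, so it is at most $8+1/c<8.75$. In both cases $R<0.98$.
\medskip

This completes the proof of (\ref{goal}) and of Theorem \ref{bound}. \qed

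\noindent{\bf Remark.} Unimodularity of $L$ alone would not suffice. Take $\fr s$ simple of rank $r$ with $N$ positive roots, $\fr g=\fr s\ltimes V_{2\rho}$, and let $\fr h\subset V_{2\rho}$ be the hyperplane invariant under a Borel subalgebra. Then $\fr l$ is unimodular, $\dim\fr g/\fr h=2N+r+1$ and $\dim V_{2\rho}=3^N$. This would allow growth like $3^{n/2}$. For $r\ge2$ such pairs are excluded by Lemma \ref{trace} with $k=2$.

\section{Proof of Theorem \ref{equal}}

The manifolds listed in the theorem are homogeneous, and their automorphism groups have dimension at least $b(n)$ by the Example. By Theorem \ref{bound} the dimension equals $b(n)$.

Conversely, let $\dim\Aut(X)=b(n)$, and retain the notation of Section 2. If $\fr s'=0$, equality in (\ref{inactive}) forces $n\le18$ and $q=n$. The fiber $P/H$ is then connected and zero-dimensional, so $X=Q$. The K\"ahler case gives $X\simeq\PP^n$.

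Suppose that $\fr s'\ne0$. By (\ref{super}) and (\ref{goal}), we have $w=0$, $y\ge1$, $n=q+3y+1$ and $\dim\fr s_0=q(q+2)$. Proposition \ref{main} gives $\dim\fr k\le3^y$, so
$$
b(n)\le3^y+3y+q(q+2).
$$
For $n\le18$ this is impossible, since $3^y+3y<(3y+1)(3y+3)$ when $y\le5$. Part {\bf (a)} follows.

Let $n\ge19$. Substituting $q=n-3y-1$ makes the right-hand side a strictly convex function of $y\in[1,m]$. It is less than $b(n)$ at $y=1$ and equals $b(n)$ at $y=m$. Hence $y=m$, $q=j$ and $\dim\fr k=3^m$. The inactive factor of $Q$ is $\PP^j$, and $\fr s_0=\fr{sl}_{j+1}$.

Since $w=0$, we have $a=\nu=1$. So $\fr k$ is irreducible. It is a principal summand, because any other would have dimension at most $2^x=1$. Its dimension now shows that it is the module $V$ of the Example. Moreover, $\fr k=[\fr s,\fr k]$ is nilpotent, and being irreducible it is abelian. By Lemma \ref{active} it commutes with $\fr s_0$. Thus
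$$
G=SL_{j+1}(\CC)\times G_m,\qquad P=P_0\times(B\ltimes V),
$$
where $SL_{j+1}(\CC)/P_0=\PP^j$.

The invariant hyperplane $\fr h\cap V$ is $V'$, and the Lie algebra of $B$ embeds in $\fr l/\fr a$. Since $\dim\fr l=n-\dim Q=2m+1$, the algebra $\fr l$ is identified with the Lie algebra of $L_m$, which has trivial center. The image of $\fr p_0$ in $\fr l$ is central, hence zero, and so $P_0\subset H$.

It follows that $H=P_0\times H'$, where $H'\subset B\ltimes V$ has identity component $V'$. The subgroup $\Gamma=H'/V'$ is discrete and cocompact in $L_m$, and $X\simeq\PP^j\times X_m(\Gamma)$. This gives Part {\bf (b)}. \qed

\end{document}
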